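# Soliton resolution for the massive Thirring model with arbitrary data of finite charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the long-time behavior of every solution of the massive Thirring model with initial data in $L^2$. No decay, smoothness, smallness or spectral condition is assumed. The solution resolves into at most countably many soliton states and a remainder that tends to zero locally uniformly. Away from finitely many rays carrying algebraic solitons, it converges to one explicit multi-soliton. For integrable data there are no such rays. We also determine the limiting distribution of the charge and the amplitude of the radiation. The proofs rest on a trace formula and on estimates for the Lax pair along timelike paths.

## 1. Introduction

We study the massive Thirring model (MTM)
$$i(u_t+u_x)+v+|v|^2u=0,\qquad i(v_t-v_x)+u+|u|^2v=0, \tag{1.1}$$
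for $q=(u,v)$ with finite charge $Q=\int|q|^2dx$. Candy [Ca] proved that (1.1) is globally well-posed in $H^s$ for all $s\ge0$, with conserved charge. The model goes back to Thirring [Th] and has a Lax pair [KM].

Candy and Lindblad [CL] proved modified scattering for small, regular, localized data. Using the inverse scattering transform of [PS], Saalmann [Sa] obtained modified scattering and soliton resolution inside the light cone for generic data in $H^2\cap H^{1,1}$. He, Liu and Qu [HLQ] treated all space-time regions for generic data with $q,q',q''\in L^{2,1}$. Here *generic* means finitely many eigenvalues, all simple, and no resonances. We remove all of these hypotheses.

Let $\mathbb H$ be the upper half-plane and $X=\overline{\mathbb H}\setminus\{0\}$. The Jost solutions $\psi_\pm$ of $q\in L^2$ define a conserved holomorphic function $a=\det(\psi_+,\psi_-)$ on $\mathbb H$. We will attach to $q$ a conserved positive measure on $X$,
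$$\nu=\mu+4\sum_jm_j\gamma_j\delta_{z_j}+4\pi\sum_{l=1}^N\delta_{s_l},\qquad \nu(X)=Q, \tag{1.2}$$
such that
$$a=(-1)^NE[\mu]\prod_jB_{z_j}^{m_j},\qquad B_w(z)=e^{-i\arg w}\frac{z-w}{z-\bar w},\qquad E[\mu](z)=\exp\Big(\frac i4\int\frac{s+z}{s-z}\,d\mu(s)\Big). \tag{1.3}$$
The *eigenvalues* $z_j\in\mathbb H$ have multiplicities $m_j$ and arguments $\gamma_j$, and there may be infinitely many. At $z_j$ we have $\psi_-=b_j\psi_++O((z-z_j)^{m_j})$ with a non-vanishing *norming function* $b_j(z)$. The measure $\mu$ lives on the real line, and its absolutely continuous part is $-\frac2{\pi s}\log|a(s)|\,ds$. The points $s_l<0$ correspond to algebraic solitons [HHP], and $a$ does not record their location. We have $N=0$ if $q\in L^1\cap L^2$ or $Q<4\pi$.

The velocity belonging to $z$ is $V(z)=\frac{1-|z|^2}{1+|z|^2}$. Thus $V(z)=c$ on the circle of radius $r(c)=\sqrt{(1-c)/(1+c)}$. For $|x|<t$ put $\tau=\sqrt{t^2-x^2}$ and define $F_\pm(t,x)$ by
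$$u=\frac{e^{i\tau}F_-+e^{-i\tau}F_+}{\sqrt{t-x}},\qquad v=\frac{e^{i\tau}F_--e^{-i\tau}F_+}{\sqrt{t+x}}. \tag{1.4}$$

**Theorem 1.1.** *Let $q$ solve (1.1) with data in $L^2$, and let $t\to\infty$.*

(a) *The measures $t|q(t,ct)|^2dc$ converge weakly to the image $V_*\nu$ of $\nu$.*

(b) *$|F_\pm(t,ct)|^2\to\kappa_\pm(c):=\mp\frac1\pi\log|a(\pm r(c))|$ in measure on $(-1,1)$.*

(c) *Define $q_{\rm rad}$ by replacing the moduli of $F_\pm$ in (1.4) with $\sqrt{\kappa_\pm(x/t)}$, and by zero for $|x|\ge t$. If $\nu$ is an absolutely continuous measure on the real line, then $\|q(t)-q_{\rm rad}(t)\|_{L^2}\to0$.*

Part (c) covers all data in $L^1\cap L^2$ without eigenvalues and resonances.

Our main result is soliton resolution. Put $\|f\|_{\rm ul}=\sup_x\|f\|_{L^2(x,x+1)}$. Let $q^J_{\rm sol}$ be the multi-soliton (see Appendix A) with eigenvalues $z_1,\dots,z_J$, multiplicities $m_j$ and norming functions
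$$\tilde b_j=(-1)^N\,b_j\,E\big[\operatorname{sgn}(|z_j|-|s|)\,\mu\big],\qquad \operatorname{sgn}0=0. \tag{1.5}$$

**Theorem 1.2.** *Let $q$ solve (1.1) with data in $L^2$. The solutions $q^J_{\rm sol}$ converge to a solution $q_{\rm sol}$, in $L^2$ at each time. For every $\varepsilon>0$,*
$$\|q(t)-q_{\rm sol}(t)\|_{L^2(x,x+1)}\to0\qquad(t\to\infty),$$
*uniformly in those $x$ with $|x/t-V(s_l)|\ge\varepsilon$ for all $l$. For data in $H^1$ the convergence is uniform pointwise convergence on this set.*

*In particular, $\|q(t)-q_{\rm sol}(t)\|_{\rm ul}\to0$ for all data in $L^1\cap L^2$, and $\|q(t)-q_{\rm sol}(t)\|_{L^\infty}\to0$ for all data in $L^1\cap H^1$.*

The next theorem includes the exceptional rays. Call $S\in L^2$ a *soliton state* if $\mu[S]=0$. By Lemma A.5, such an $S$ is an $L^2$-limit of finite multi-solitons, and it is a single algebraic soliton if $\nu[S]=4\pi\delta_s$ with $s<0$.

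**Theorem 1.3.** *Let $q$ solve (1.1) with data in $L^2$, and let $t_n\to\infty$. Along a subsequence there are at most countably many soliton states $S^k$ and mutually diverging positions $x_n^k$ such that*
$$\lim_{K\to\infty}\limsup_{n\to\infty}\Big\|q(t_n)-\sum_{k\le K}S^k(\cdot-x^k_n)\Big\|_{\rm ul}=0,\qquad \sum_k\nu[S^k]=\nu-\mu.$$
*Moreover $x_n^k/t_n\to c^k\in(-1,1)$, the measure $\nu[S^k]$ is carried by $\{V=c^k\}$, and the eigenvalues of $S^k$ are simple.*

We compare these results with [Sa, HLQ].

(i) They hold in the whole charge class. Resonances, multiple or infinitely many eigenvalues, algebraic solitons and a singular part of $\mu$ are all allowed.

(ii) They give no rate. The rate $t^{-1/2}$ of the generic theory fails even for some soliton-free data in $C_c^\infty$ (Remark 6.1).

(iii) We do not identify the phases of $F_\pm$, nor the positions of the algebraic solitons beyond leading order. For the defocusing cubic Schrödinger equation, X. Chen [Ch] showed that the usual logarithmic phase law can fail for $L^2$ data.

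Several ideas come from earlier work. The trace formula and the equicontinuity argument follow Bahouri–Perelman [BP] and Harrop-Griffiths–Killip–Vişan [HKV] on the derivative Schrödinger equation. Combining a local model with conservation of mass, as in Section 5.2, is the scheme of [Ch], and the model is the one of [DZ]. The differentiation in Section 5.1 was suggested by Shkarin's work [Sh] on the Volterra operator. A Bäcklund transformation for (1.1) is used in [CPS].

Section 2 sets up the scattering data and Section 3 outlines the proofs. Theorem 1.1 is proved in Sections 4 and 5, and Theorems 1.2 and 1.3 in Section 6.

## 2. Scattering data for finite charge

Write $z=\lambda^2\in X$ with $\lambda$ in the first quadrant, $\gamma=\arg z$, $k=\frac14(z-z^{-1})$ and $[f]=\begin{pmatrix}0&\bar f\\ f&0\end{pmatrix}$. System (1.1) is the compatibility condition of $\psi_x=L\psi$ and $\psi_t=A\psi$, where
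$$\begin{aligned}L&=\tfrac i4(|u|^2-|v|^2)\sigma_3-\tfrac{i\lambda}2[v]+\tfrac i{2\lambda}[u]+ik\sigma_3,\\ A&=-\tfrac i4|q|^2\sigma_3-\tfrac{i\lambda}2[v]-\tfrac i{2\lambda}[u]+\tfrac i4(z+z^{-1})\sigma_3.\end{aligned}$$
The phase $\theta=\frac14\big(z(t+x)+(t-x)/z\big)$ satisfies
$$\operatorname{Im}\theta=(x-V(z)t)\operatorname{Im}k,\qquad \operatorname{Im}k=\tfrac14(|z|+|z|^{-1})\sin\gamma. \tag{2.1}$$
Transfer matrices preserve $|\psi|^2$ for $z>0$, and $J(\psi)=|\psi_2|^2-|\psi_1|^2$ for $z<0$. The *reflection* $(u,v)(t,x)\mapsto(v,u)(t,-x)$ preserves (1.1). It exchanges left with right and $z$ with $1/\bar z$.

### 2.1. Jost solutions

Let $g=\frac14\int_{-\infty}^x(|u|^2-|v|^2)$ and $\tilde q=e^{2ig}q$. The substitution $\psi=e^{-ikx}e^{ig\sigma_3}f$ gives
$$f_1'=2ikf_1+W_{12}f_2,\qquad f_2'=W_{21}f_1,\qquad W=-\tfrac{i\lambda}2[\tilde v]+\tfrac i{2\lambda}[\tilde u]. \tag{2.2}$$

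**Lemma 2.1.** *For $q\in L^2$ and $z\in\mathbb H$ there are unique solutions $e^{\pm ikx}\phi_\pm$ of $\psi_x=L\psi$ with $\phi_+(+\infty)=e_1$ and $\phi_-(-\infty)=e_2$. They are holomorphic in $z$. For bounded charge and $z$ in a compact set, $\phi_\pm$ are bounded and Lipschitz in $q$, uniformly in $x$, and*
$$|\phi_{-,1}(x)|+|\phi_{+,2}(x)|\le C\int e^{-2|x-y|\operatorname{Im}k}|q(y)|\,dy. \tag{2.3}$$

*Proof.* Iterate (2.2) from $-\infty$. By Young's inequality,
$$\iint_{y<x}e^{-2(x-y)\operatorname{Im}k}|W_{21}(x)W_{12}(y)|\,dy\,dx\le \frac Q{2\sin\gamma}.$$
Hence the $n$-th term of the series for $f_2$ is at most $(Q/2\sin\gamma)^n/n!$. This gives the claims for $\phi_-$, and $\phi_+$ is treated in the same way. ∎

We put $a[q]=\det(\phi_+,\phi_-)$. Truncating the potential shows that
$$\phi_{-,2}(x)=a[q1_{(-\infty,x)}],\qquad \phi_{+,1}(x)=a[q1_{(x,\infty)}]. \tag{2.4}$$

By a *smooth solution* we mean one with data in $C_c^\infty$. It stays in this class, and $\psi_\pm=e^{\pm i\theta}\phi_\pm$ solve both Lax equations. So $a$ is conserved and
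$$\psi_\pm(p)=T(p)\,\psi_\pm(0,0),\qquad p=(t,x), \tag{2.5}$$
where $T(p)$ is the transfer matrix from the origin. For fixed $p$, it is bounded in terms of $Q$, locally uniformly in $\lambda\neq0$. To see this, integrate along two horizontal segments and a vertical segment $x=y\in[0,1]$ on which $\int|q|^2dt\le |t|Q$. By approximation, conservation of $a$ and (2.5) hold for all $L^2$ solutions, with $T(p)$ holomorphic in $\lambda\ne0$. In particular the $b_j$ can be taken independent of $p$.

### 2.2. The trace formula

A potential is *regular* if it is a smooth function times the indicator of a bounded interval.

**Lemma 2.2.** *For regular $q$, formulas (1.2) and (1.3) hold with $N=0$, finitely many eigenvalues, and $d\mu=-\frac2{\pi s}\log|a(s)|\,ds\ge0$. This defines $\nu[q]$.*

*Proof.* The Jost solutions are holomorphic in $\lambda\neq0$. For large $z\in X$, the function $h=\lambda f_1-\bar{\tilde v}f_2$ satisfies, on the support of $q$,
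$$h'=2ikh+O(|h|+|f_2|),\qquad f_2'=-\tfrac i2|v|^2f_2-\tfrac i2\tilde vh+O(z^{-1})(|h|+|f_2|).$$
Use Gronwall's inequality and integrate $\tilde vh$ by parts. For small $z$ do the same with $h=\lambda^{-1}f_1-\bar{\tilde u}f_2$. We find that $\phi_-$ is bounded on $X$ and that
$$\phi_{-,2}=\exp\Big(\mp\frac i4\int_{-\infty}^x|q|^2\Big)+O(z^{\mp1})\qquad\text{as } z^{\pm1}\to\infty. \tag{2.6}$$
Also $|a|\le1$ for $z>0$, and $|\phi_{-,2}|\ge1$ for $z<0$. The canonical factorization gives (1.3) up to a unimodular constant.

For $z<0$, define $\arg\phi_{-,2}$ by continuity in $x$, starting from $0$. It is continuous in $z$. By (2.6), $\arg a$ runs from $-Q/4$ to $Q/4$ along the negative axis. The argument of $B_{z_j}$ runs from $-\gamma_j$ to $\gamma_j$, and that of $E[\mu]$ from $-\mu(\mathbb R)/4$ to $\mu(\mathbb R)/4$. Hence $\nu(X)=Q$ and the constant is $1$. ∎

Weak convergence of measures on $X$ is tested against bounded continuous functions.

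**Lemma 2.3.** *If $q_n$ are regular and $\nu[q_n]\to\nu$ weakly, then along a subsequence $a[q_n]$ converges locally uniformly to a function (1.3), with $\nu$ as in (1.2). The $z_j$ and $s_l$ are the limits of the zeros in $\mathbb H$ and on the negative axis.*

*Proof.* For each $\varepsilon>0$, boundedly many zeros have argument above $\varepsilon$. If $w$ tends to the negative axis, then $B_w\to-1$ and $4\arg w\to4\pi$. For zeros $w=re^{i\gamma}$ with small $\gamma$, use
$$\log B_w=\frac i2\int_{-\gamma}^\gamma\frac{re^{i\varphi}+z}{re^{i\varphi}-z}\,d\varphi=\log E[4\gamma\delta_r]+O(\gamma^2).\qquad∎$$

The function (1.3) is of bounded type. By uniqueness of the Nevanlinna factorization, it determines $z_j$, $m_j$ and $\mu$.

### 2.3. Equicontinuity

Put $\ell=(r+r^{-1})^{-1}$ and, with $I$ ranging over intervals,
$$\eta_r(q)=\sup_{|I|\le\ell}\Big(r^{1/2}\Big|\int_I\tilde v\Big|+r^{-1/2}\Big|\int_I\tilde u\Big|\Big)\le C\|q\|_{\rm ul}.$$

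**Lemma 2.4.** *There is $C=C(Q)$ such that $|\phi_{-,1}|<|\phi_{-,2}|$ for all $x$ whenever $|z|=r$ and $C\eta_r<\gamma<\pi$. In particular $a(z)\ne0$.*

*Proof.* Let $r/2\le|z|\le2r$. On an interval of length $\ell$ we have $\int|W|\le C\sqrt Q$, and the primitive of $W$ is $O(\eta_r)$. Integrating by parts, the transfer matrix of $ik\sigma_3+W$ is
$$\tilde T=e^{ik\ell\sigma_3}+O(\eta_r). \tag{2.7}$$
On $|z|=r$, the Hermitian form $J(\tilde T\psi)-J(\psi)$ is at least $c_0\sin\gamma\,|\psi|^2$ when $W=0$. The perturbation of the form vanishes at $\gamma=\pi$, and its $\gamma$-derivative is $O(\eta_r)$ by Cauchy's estimate. So the form is positive for $C\eta_r<\gamma<\pi$. Since $\psi_-\to0$ at $-\infty$, we get $J(\psi_-)>0$ everywhere. ∎

A bounded subset of $L^2$ is *equicontinuous* if translations act uniformly continuously on it. Such a set is precompact in $L^2_{\rm loc}$. The property is preserved by truncation to intervals and by passing between $q$ and $\tilde q$.

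**Proposition 2.5.** *A bounded family of regular potentials is equicontinuous if and only if the measures $\nu[q]$ are tight on $X$.*

*Proof.* Let $R>1$, $\varkappa=\frac12(R+R^{-1})$, and let $\eta_R$ be small. We claim that
$$\frac12\int\frac{s^2d\mu}{s^2+R^2}+\sum_jm_j\alpha(z_j)=\frac12\int\frac{\xi^2|\mathcal F\tilde v(\xi)|^2}{\xi^2+\varkappa^2}\,d\xi+O(\eta_R^2+R^{-1}). \tag{2.8}$$
Here $\mathcal F$ is the unitary Fourier transform, and $\alpha(w)=\arg(w^2+R^2)$ is taken in $(-\frac\pi2,\frac\pi2)$ for $|w|<R$ and in $(0,2\pi)$ otherwise.

By (1.3), the left side is the increment of $\arg a$ along the path from $-\infty$ to $-R$ and then along the circle to $iR$. By Lemma 2.4, $\phi_{-,2}$ has no zeros on this path for any $x$. So the increment equals $Q/4+\operatorname{Im}\log a(iR)$, where the logarithm is defined by continuity in $x$.

At $z=iR$ the ratio $y=f_1/f_2$ satisfies $|y|<1$, and then $|y|\le C\eta_R$ by (2.7). Moreover
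$$y'=-\varkappa y+W_{12}-W_{21}y^2,\qquad(\log f_2)'=W_{21}y.$$
Therefore
$$\log a(iR)=-ig(\infty)+\iint_{x'<x}e^{-\varkappa(x-x')}W_{21}(x)W_{12}(x')\,dx'dx+O(\eta_R^2).$$
The terms of the double integral that contain $\tilde u$ are $O(R^{-1})$. Plancherel's theorem now gives (2.8).

Suppose the family is equicontinuous. Then $\eta_R\to0$ uniformly, and the right side of (2.8) tends to zero uniformly. By Lemma 2.4, the boundedly many zeros with $\gamma_j>\pi/2$ lie in a fixed disc, so they contribute $O(R^{-2})$. All other terms are non-negative, and $\alpha(w)\ge\arg w$ for $|w|\ge R$. Hence $\nu(|z|\ge R)\to0$ uniformly. Tightness at $0$ follows by reflection.

Conversely, let the measures be tight. Suppose $\int_{|\xi|>K_n}|\mathcal F\tilde v_n|^2\ge c_0>0$ with $K_n\to\infty$. By Cauchy–Schwarz,
$$\eta_R^2\le C\int\min(|\xi|/R,R/|\xi|)^{1/2}|\mathcal F\tilde v|^2d\xi+CQR^{-2},$$
so $\int_1^\infty\eta_R^2\,dR/R\le CQ$. Choose $R_n\in[\sqrt{K_n},K_n]$ with $\eta_{R_n}(q_n)\to0$. The left side of (2.8) is at most $C\int\min(1,|z|^2/R_n^2)\,d\nu[q_n]$, which tends to zero. The right side does not, a contradiction. Reflection handles $\tilde u$. ∎

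Now let $q$ be an $L^2$ solution. Fix smooth solutions $q^m\to q$ such that $\nu[q^m]$ converges weakly, and call the limit $\nu$. Then (1.2) and (1.3) hold. Since each $\nu[q^m]$ is conserved, **the orbit $\{q(t)\}$ is equicontinuous**. We show in Section 4 that $\nu$ does not depend on the approximation.

## 3. Strategy of the proofs

Call $x_n$ *vacuum points* for a sequence of potentials $q_n$ if $q_n(x_n+\cdot)\to0$ in $L^2_{\rm loc}$. We pass to subsequences without further comment.

**Step 1.** Cutting a potential at vacuum points splits its measure as $\nu=\nu^-+\nu^+$ (Proposition 4.3).

**Step 2.** If the cut is made in $q(t_n)$ near $x=ct_n$, the right part has velocities $\ge c$ and the left part has velocities $\le c$ (Proposition 4.4). The proof joins the cut to the initial line by a path on which the solution has bounded $L^2$ norm.

**Step 3.** A local limit of the solution therefore has its measure on one circle. A point mass of $\mu$ at the stationary point is excluded by differentiating (2.5) in $z$ (Lemma 5.1). So all local limits are soliton states.

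**Step 4.** We remove the eigenvalues by Bäcklund transformations, apply Step 3, and put them back.

## 4. Analysis along timelike paths

Fix a compact interval $\mathcal I\subset(0,\infty)$ and let $|z|\in\mathcal I$. Fix $c'\in(-1,1)$ with $c'>\max_{\mathcal I}V$. A path $\Gamma$ is *admissible* if it consists of horizontal segments directed to the right, parametrized by $x$, and future-directed segments of velocity $c'$, parametrized by $t$. We consider a smooth solution, or a regular potential if $\Gamma$ is horizontal, and assume $\int_\Gamma|q|^2\le\Lambda$.

Let $Y$ be the transfer matrix of $f=e^{i\theta}\psi$ along $\Gamma$. Then
$$f_1'=i(2\theta'+h)f_1+w_{12}f_2,\qquad f_2'=-ihf_2+w_{21}f_1,$$
where $h=O(|q|^2)$ is real and $w_{12},w_{21}=O(|q|)$. By (2.1), $\operatorname{Im}\theta'\ge c_0\sin\gamma$. From the form of $L$ and $A$,
$$|w_{12}+\bar w_{21}|\le C|q|\sin\tfrac\gamma2,\qquad|w_{12}-\bar w_{21}|\le C|q|\cos\tfrac\gamma2.$$
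Completing the square gives $(|f|^2)'\le C\tan\frac\gamma2\,|q|^2|f|^2$, so
$$\|Y\|\le\exp\big(C\Lambda\tan\tfrac\gamma2\big). \tag{4.1}$$
For horizontal paths ending beyond the support, $\phi_-=Ye_2$ on the left and $\phi_+=(Y_{22},-Y_{21})$ on the right. Hence $\phi_\pm$ obey (4.1) for all $q\in L^2$.

Applying this to the two tails gives $|a|\le C_R\exp\big(C\tan\frac\gamma2\int_{|x|>R}|q|^2\big)$ for every $R$. A point mass $m$ of $\mu$ at $-r$ would force $|a(re^{i\gamma})|\ge c_0\exp(\frac m4\tan\frac\gamma2)$ as $\gamma\to\pi$. So **$\mu$ has no atoms on the negative axis**.

**Lemma 4.1.** *Let $\mathcal I'$ be a compact interval interior to $\mathcal I$, and let $\varepsilon>0$. There is $\epsilon_1>0$, depending on $\Lambda$ but not on $\Gamma$ or $q$, with the following property. For all $r\in\mathcal I'$ outside a set of measure $\varepsilon$, and all $z=re^{i\gamma}$ with $\pi-\epsilon_1\le\gamma\le\pi$,*
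$$|Y_{22}|^2-|Y_{12}|^2\ge\tfrac12,\qquad|Y_{22}|^2-|Y_{21}|^2\ge\tfrac12.$$

*Proof.* Put $\epsilon=\pi-\gamma\le\pi/2$. Then
$$J(f)'\ge\epsilon\big(c_0|f_1|^2-C|q||f_1||f_2|\big). \tag{4.2}$$
Divide $\Gamma$ into pieces of length one and a shorter last piece. Call a piece *good* if it has length one and $\int|q|^2\le\delta_0$ on it, where $\delta_0$ is a small constant. The number of other, *bad*, pieces is bounded. On a bad piece $J$ decreases by at most $C\epsilon|f|^2$, with $f$ evaluated at its start.

On a good piece the transfer matrix is within $C\sqrt{\delta_0}$ of a diagonal matrix. If $|f_1|\ge|f_2|/2$ at the start, then $|f_1|$ stays comparable to the initial $|f|$, and the integral of (4.2) is non-negative. Otherwise $|f_1|\le\frac34|f_2|$ throughout, and $J'\ge-C\epsilon|q|^2J$. So along a run of good pieces, a non-negative $J$ is multiplied by at least $e^{-C\epsilon}$.

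The transfer matrix $Y^\circ$ of such a run therefore preserves the cone $J\ge0$. This implies $\|Y^\circ\|\le3|Y^\circ_{22}|$. Also $|Y^\circ_{22}|\ge e^{-C}$. Thus $\log|Y^\circ_{22}|+C$ is a positive harmonic function on $\{|z|\in\operatorname{int}\mathcal I,\ \pi/2<\gamma<\pi\}$, and by (4.1) it is bounded at a fixed interior point.

Let $f$ start at $e_2$. Summing over the runs gives a positive harmonic function $H$, bounded at that point, with $\log|f|\le H$ at the start of every bad piece. By the weak-type estimate for the nontangential maximal function, $\sup_{\epsilon\le1}H(re^{i(\pi-\epsilon)})\le K$ for all $r\in\mathcal I'$ outside a set of measure $C/K$. For these $r$, induction over the pieces gives $J\ge e^{-C\epsilon}-C\epsilon e^{2K}\ge\frac12$, provided $\epsilon$ is small.

This proves the first inequality. The second follows from the transposed system along the reversed path, which has the same structure. ∎

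Let $\Gamma_n$ consist of $\Gamma_n'$ followed by $\Gamma_n''$, with a common bound $\Lambda$. Write $a_n,a_n',a_n''$ for the $(2,2)$ entries of the three transfer matrices. Then
$$a_n=a_n'a_n''+Y''_{n,21}Y'_{n,12}. \tag{4.3}$$

**Lemma 4.2.** *Suppose $Y''_{n,21}\to0$ and $a_n\to a_\infty\not\equiv0$ locally uniformly in $\mathbb H\cap\{|z|\in\operatorname{int}\mathcal I\}$. Let $\mathcal I_1<\mathcal I_2$ be compact intervals interior to $\mathcal I$. There are arbitrarily small $\epsilon_1>0$ and radii $r_{i,n}\in\mathcal I_i$ such that, for large $n$, the functions $a_n$ and $a_n'a_n''$ have equally many zeros in the box*
$$\{r_{1,n}\le|z|\le r_{2,n},\ \pi-\epsilon_1\le\gamma\le\pi\},$$
*and $|a_n'|\ge c_0>0$ on its boundary.*

*Proof.* Choose radii that are allowed by Lemma 4.1 for both parts. Choose $\epsilon_1$ so that $a_\infty$ has no zeros on the top side. On the bottom and the two lateral sides, the last term of (4.3) is smaller in modulus than $a_n'a_n''$, and $|a_n'|^2\ge\frac12$. On the top side this term tends to zero, $a_n$ is bounded below, and $a_n''$ is bounded. Rouché's theorem applies. ∎

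**Proposition 4.3.** *Let $q_n$ be regular with $\nu[q_n]\to\nu$, and let $x_n$ be vacuum points. If $\nu^-$ and $\nu^+$ are limits of the measures of the parts to the left and right of $x_n$, then $\nu=\nu^-+\nu^+$. The three kinds of terms in (1.2) add separately.*

*Proof.* The limits exist by Proposition 2.5. By (2.3), $\phi_{+,2}(x_n)\to0$. So (4.3) gives $a=a^-a^+$ for the limit functions of Lemma 2.3, and the eigenvalues and the measures $\mu$ add. Lemma 4.2, applied to a small box around each of the finitely many points $s_l,s_l^\pm$, shows that these points add too. ∎

Given $t_n\to\infty$, let $q_n=q^{m(n)}$, where $m(n)\to\infty$ so fast that $\|q_n(t_n)-q(t_n)\|_{L^2}\to0$.

**Proposition 4.4.** *Let $x_n$ be vacuum points for $q(t_n)$ with $x_n/t_n\to c\in[-\infty,\infty]$. For the potentials $q_n(t_n)$, the measure $\nu^+$ is carried by $\{V\ge c\}$ and $\nu^-$ by $\{V\le c\}$.*

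*Proof.* By reflection it suffices to treat $\nu^+$. Take $\mathcal I$ with $\max_{\mathcal I}V<c'<c''<\min(c,1)$. Let $\Gamma_n'$ be the polygon
$$(0,\sqrt{t_n})\to(0,y)\to(t_n,y+c't_n)\to(t_n,x_n),\qquad 0\le y-\sqrt{t_n}\le(c''-c')t_n.$$
It is admissible for large $n$. By conservation of charge, the average over $y$ of $\int|q_n|^2$ along the middle segment is at most $Q(q_n)/(c''-c')$. Choose $y$ so that this bound holds. Let $\Gamma_n''$ run from $(t_n,x_n)$ horizontally beyond the support.

By zero curvature, $a_n=a[q_n(0)1_{(\sqrt{t_n},\infty)}]$. This potential tends to zero in $L^2$. So $a_n\to1$, and $a_n$ has no zeros with $\gamma\ge\pi/2$ by Lemma 2.4. Now (4.3) gives $a_n'a_n''\to1$, where $a_n''\to a^+$. By (4.1),
$$\log|a^+|\ge-C\tan\tfrac\gamma2\qquad\text{for }|z|\in\operatorname{int}\mathcal I.$$
Hence $a^+$ has no zeros there, and $\mu^+$ vanishes on $\operatorname{int}\mathcal I$.

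By Lemma 4.2, neither $a_n'$ nor $a_n''$ has zeros in the box. So no $|s_l^+|$ lies between $\mathcal I_1$ and $\mathcal I_2$. The function $\log|a_n'|$ is harmonic in the box, non-negative on its bottom, and bounded below on its boundary. Thus $\log|a_n'|\ge-C(\pi-\gamma)$ away from the lateral sides. It follows that $\log|a^+|\le C(\pi-\gamma)$ there, so $\mu^+$ vanishes on the corresponding part of the negative axis. Since $\mathcal I,\mathcal I_1,\mathcal I_2$ are arbitrary, the claim follows. ∎

*Proof of Theorem 1.1(a).* Let $c$ not be an atom of $V_*\nu$. By the pigeonhole principle there are vacuum points on either side of $ct_n$, within distance $\sqrt{t_n}$. For both choices, Propositions 4.3 and 4.4 give $\nu^+=\nu|_{\{V>c\}}$. Hence $\int_{x>ct}|q|^2dx\to\nu(V>c)$. ∎

This limit does not involve the approximation $q^m$. The function $a$ determines $z_j,m_j,\mu$, and $V$ is injective on the negative axis. So $\nu$ depends only on $q$. A diagonal argument shows that $\nu[q]$ is weakly continuous on $L^2$. Propositions 2.5, 4.3 and 4.4 therefore hold for $L^2$ potentials.

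If $q\in L^1\cap L^2$, approximate it in both norms. Then $a[q^m]$ converges locally uniformly on $X$ and has modulus at least one on the negative axis. No zeros can approach that axis, so $N=0$.

## 5. Analysis at the stationary phase points

On the ray $x=ct$ we have $\theta=\frac\tau4(z/r+r/z)$ with $r=r(c)$. The stationary points are $z=\pm r$.

### 5.1. Point masses

**Lemma 5.1.** *Let $t_n\to\infty$. Let $x_n^\pm$ be vacuum points for $q(t_n)$ with $x_n^\pm/t_n\to c\in(-1,1)$ and $x_n^+-x_n^-=O(\log t_n)$. Let $a^-,\mu^-$ be the limits for the part to the left of $x_n^-$, and $a^+,\mu^+$ those for the part to the right of $x_n^+$. Put $r=r(c)$.*

(a) *$\mu^-(\{r\})+\mu^+(\{r\})=\mu(\{r\})$.*

(b) *If $x_n^\pm-ct_n=O(\log t_n)$, the two summands are equal.*

(c) *If $x_n^+-x_n^-=o(\log t_n)$, then $a^-a^+$ vanishes to order at least $m_j-1$ at each $z_j$.*

*Proof.* Use the variable $w=(r+z)/(r-z)$ on half-planes $\operatorname{Im}w>w_0\ge1$. There $\phi_\pm$ are uniformly bounded, by (4.1). Put
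$$\operatorname{ty}f=-\limsup_{y\to\infty}y^{-1}\log|f(iy)|.$$
We use three standard facts about mean type [dB, Chapter 1].

- It is additive under products of functions of bounded type.
- For bounded $f$ we have $|f(w)|\le\|f\|_\infty e^{-(\operatorname{Im}w-w_0)\operatorname{ty}f}$.
- The function (1.3) has type $M:=\mu(\{r\})/4$.

The bounded functions of type at least $M$ thus form an ideal $\mathcal J$, closed under bounded pointwise limits. Derivatives of its elements belong to it after $w_0$ is increased.

The vector $\phi_+(0,0)$ has type zero. Indeed, it differs from $\phi_+(0,R)$ by a bounded matrix with bounded inverse, and $\operatorname{ty}\phi_{+,1}(0,R)\le\frac14\int_R^\infty|q(0)|^2$ by (2.4). The same holds for $\phi_-$. Choose a linear functional whose values $g_\pm$ on $\phi_\pm(0,0)$ both have type zero.

For a sequence $y_n$ with $y_n/t_n\to c$, let $M_\pm(y)$ be the types of the limits of $\phi_\pm(t_n,y_n)$. Their determinant is $a$, so
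$$M_-(y)+M_+(y)\le M. \tag{5.1}$$
Put $f_\pm=g_\mp\phi_\pm(t_n,y_n)$. By (2.5), $e^{-i\theta}f_--e^{i\theta}f_+$ equals $a\,T(t_n,y_n)$ applied to a constant vector. For each fixed $n$ this gives
$$e^{-i\theta}f_-\equiv e^{i\theta}f_+\pmod{\mathcal J}. \tag{5.2}$$
Differentiate in $w$ and take the tensor product with (5.2). The exponentials cancel:
$$2i\theta'f_-\otimes f_+\equiv f_-'\otimes f_+-f_+'\otimes f_-\pmod{\mathcal J}. \tag{5.3}$$
The right side is bounded uniformly in $n$, while $\theta'/t_n$ tends to a non-zero rational function.

Let $y_n'-y_n=O(\log t_n)$. By (4.1), $\phi_+(t_n,y_n')=Z_n\phi_+(t_n,y_n)$ with $\|Z_n\|\le Ce^{2|y_n'-y_n|\operatorname{Im}k}$. Since $\operatorname{Im}k\le C/w_0$, we have $\|Z_n\|\le C\sqrt{t_n}$ if $w_0$ is large. Apply $1\otimes Z_n$ to (5.3), divide by $t_n$, and let $n\to\infty$. This gives $M_-(y)+M_+(y')\ge M$.

The same holds with $y$ and $y'$ exchanged. Together with (5.1), it follows that $M_\pm(y)=M_\pm(y')$ and $M_-+M_+=M$. By (2.3) and (2.4), $4M_\pm(x^\pm)=\mu^\pm(\{r\})$. This proves (a).

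For (b), take $y_n=ct_n$ and put $f^\#(w)=\overline{f(-\bar w)}$. Then $\theta^\#=\theta$, so (5.2) gives $f_-f_-^\#\equiv f_+f_+^\#$ in each component, also in the limit. If $M_-<M_+$, the difference has type $2M_-<M$ in some component. This is impossible, and so is $M_+<M_-$.

For (c), choose the functional with $g_\pm(z_j)\neq0$. Now (5.2) holds modulo $(z-z_j)^{m_j}$, and (5.3) holds modulo $(z-z_j)^{m_j-1}$. Near $z_j$ we have $\|Z_n\|=t_n^{o(1)}$, and $\lim\theta'/t_n$ does not vanish. Pass to the limit as before. ∎

### 5.2. The radiation

*Proof of Theorem 1.1(b) and (c).* Write $a^\pm,\mu^\pm$ for the data of the two parts of the potential at a point, and $E^\pm=E[1_{s<0}\mu^\pm]$. The maximum principle for regular potentials, followed by approximation, gives
$$|\phi_{\pm,i}|\le|E^\pm|\qquad(i=1,2). \tag{5.4}$$
So $\phi_\pm$ have nontangential limits almost everywhere. The quantities $|\phi_\pm(s)|^2$ for $s>0$ and $J(\phi_\pm(s))$ for $s<0$ do not depend on $x$. By the trace formula, $|a^\pm(s)|\to1$ in measure as $x\to\pm\infty$. Hence, almost everywhere,
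$$|\phi_\pm(s)|\ge1\quad(s>0),\qquad|J(\phi_\pm(s))|\le1\quad(s<0). \tag{5.5}$$

The absolutely continuous part of $V_*\nu$ has density $\rho=2(\kappa_++\kappa_-)/(1-c^2)$. Take a compact set $\mathcal K\subset(-1,1)$ of almost full measure that is null for the singular part. By Egorov and Lusin, we may assume that the nontangential limits of $\phi_\pm(0,0)$ at $\pm r(c)$ are attained uniformly on $\mathcal K$ in each cone, are continuous on $\mathcal K$, and satisfy (5.5) and $a\ne0$.

Let $\mathcal K_t$ be the set of $c\in\mathcal K$ with $\int_{|x-ct|<h}|q(t)|^2\le Mh/t$ for all $h>0$. By the maximal inequality, $|\mathcal K\setminus\mathcal K_t|\le CQ/M$. We claim that, uniformly for $c\in\mathcal K_t$ and with $x=ct+\sqrt t\,\xi$,
$$\sum_\pm\int_0^1\big(|F_\pm|-\sqrt{\kappa_\pm(c)}\big)^2d\xi\le C_{\mathcal K}\Big(\int_0^1t|q|^2d\xi-\rho(c)\Big)+o(1). \tag{5.6}$$
It suffices to consider sequences $t_n\to\infty$ and convergent $c_n\in\mathcal K_{t_n}$. We drop the index $n$.

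*Rescaling.* Fix a sign. Put $z=\pm r+r\zeta/\sqrt\tau$, where $r=r(c)$ and $\tau=t\sqrt{1-c^2}$. Let $\theta_0=\theta(\pm r;t,x)$ and $\alpha=\frac14(r+r^{-1})\sqrt{t/\tau}$. Then
$$\Psi:=e^{-i\theta_0\sigma_3}(\psi_+,\psi_-)=\Phi\,e^{i(\pm\zeta^2/4+\alpha\xi\zeta+o(1))\sigma_3},$$
where the entries of $\Phi$ are those of $(\phi_+,\phi_-)$ up to unimodular factors.

Near $+r$, the matrix $\Phi$ is bounded by (4.1). The equation for its off-diagonal entries, integrated over a unit $\xi$-interval, shows that they are $O((\operatorname{Im}\zeta)^{-1/2})$.

Near $-r$, note that the points $x$ are vacuum points and that $-r$ is not among the $s_l$. By Proposition 4.3, $a^\pm$ have no zeros in a fixed neighborhood of $-r$. So $|a^\pm|=(1+o(1))|E^\pm|$, and $|E^\pm|\ge1$. By (5.4), the ratios $y_+=\phi_{+,2}/a^+$ and $y_-=\phi_{-,1}/a^-$ are at most $1+o(1)$ in modulus. Their Riccati equations then give $y_\pm=O((\operatorname{Im}\zeta)^{-1/2})$. Since $a^+a^-(1-y_+y_-)=a$, Harnack's inequality bounds $\Phi$ locally uniformly.

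In both cases $\Phi$ has a limit. The limit is $O(1+1/\operatorname{Im}\zeta)$, has constant non-zero determinant, and has off-diagonal entries tending to zero as $\operatorname{Im}\zeta\to\infty$.

*The limit equation.* By (2.5), (5.4) and (1.3), $\log\|T\|$ is bounded on bounded subsets of $\{\operatorname{Im}\zeta>0\}$ by a constant plus a positive superharmonic function on this half-plane, whose value at $\zeta=i$ is bounded. Such functions are bounded in $L^1$ on bounded sets. Also $\log\|T\|$ is subharmonic and symmetric under $\zeta\mapsto\bar\zeta$. So $T$ is locally bounded in the $\zeta$-plane.

The limit $\Psi$ is therefore entire in $\zeta$. For real $\zeta$ it is an $SU(2)$ or $SU(1,1)$ matrix, respectively, times the boundary value of $(\phi_+,\phi_-)(0,0)$. The entire function $\Psi_\zeta\Psi^{-1}$ is $O\big((1+|\zeta|)(1+1/|\operatorname{Im}\zeta|)^3\big)$. By subharmonicity of the logarithm of its norm, it is a polynomial of degree at most one. Letting $\zeta\to i\infty$ gives
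$$\Psi_\zeta=\big(\pm\tfrac{i\zeta}2\sigma_3+H(\xi)\big)\Psi,$$
with $H\in su(2)$ or $su(1,1)$, respectively. A real shift of $\zeta$ removes the diagonal of $H$.

This is the parabolic cylinder equation. Put $h=|H_{21}|^2$. Each column of $\Psi$ is recessive in one of the two upper quadrants. By the standard asymptotics, the columns are
$$C_1e^{\pm i\zeta^2/4}\zeta^{ih}(e_1+o(1)),\qquad C_2e^{\mp i\zeta^2/4}\zeta^{-ih}(e_2+o(1)),$$
each along the imaginary axis and along the real half-line bounding its quadrant. Hence $|a(\pm r)|^2=n_1n_2e^{\mp2\pi h}$, where $n_1,n_2$ are the values of $|\cdot|^2$, respectively $|J|$, on the columns for real $\zeta$. By (5.5), $h\ge\kappa_\pm(c)$.

*Return to $q$.* Let $\mathbf e_\pm=(r^{-1/2},\mp r^{1/2})e^{-2i\theta(\pm r;t,x)}$. Let $G_\pm(\xi)$ be the weak limits of $\sqrt\tau\langle q,\mathbf e_\pm\rangle/(r+r^{-1})$. The equation $\psi_x=L\psi$ passes to the limit as $\Psi_\xi=(i\alpha\zeta\sigma_3+W)\Psi$, with $W$ off-diagonal and $|W_{21}|=2\alpha|G_\pm|$. Compatibility with the $\zeta$-equation gives $W_{21}=\pm2\alpha H_{21}$. Thus $|G_\pm|^2\ge\kappa_\pm(c)$.

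Write $\sqrt\tau q=G_+\mathbf e_++G_-\mathbf e_-+R$. Since $\langle\mathbf e_+,\mathbf e_-\rangle\to0$ weakly,
$$\int_0^1t|q|^2d\xi=\frac2{1-c^2}\int_0^1\big(|G_+|^2+|G_-|^2\big)d\xi+\frac t\tau\int_0^1|R|^2d\xi+o(1).$$
By (1.4), $\big||F_\pm|-|G_\pm|\big|\le C|R|+o(1)$ in $L^2(0,1)$. Finally $(|G_\pm|-\sqrt{\kappa_\pm})^2\le|G_\pm|^2-\kappa_\pm$. This proves (5.6).

*Conclusion.* Integrate (5.6) over $\mathcal K_t$. By part (a) and compactness of $\mathcal K$, the limit superior of the right side is at most $C_{\mathcal K}\sup_t\int_{\mathcal K\setminus\mathcal K_t}\rho$. This is small for large $M$. Translation by $\xi/\sqrt t$ is continuous in $L^2_{\rm loc}$, so (b) follows.

In case (c) we have $Q=\int\rho$. By (5.6), the $\xi$-averaged charge outside $\mathcal K_t$ is at most $Q-\int_{\mathcal K_t}\rho+o(1)$, which is small. Also $t|q_{\rm rad}|^2\le2\rho$. On $\mathcal K_t$ we use the integrated form of (5.6). ∎

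## 6. Soliton resolution

*Proof of Theorem 1.3.* Suppose $q(t_n,x_n+\cdot)\to S\neq0$ in $L^2_{\rm loc}$ and $x_n/t_n\to c$. Choose $\ell_n\to\infty$ with $\ell_n=o(\log t_n)$, so slowly that the difference tends to zero in $L^2(-2\ell_n,2\ell_n)$. Then $x_n\pm\ell_n$ are vacuum points, and Proposition 4.3 gives
$$\nu=\nu^-+\nu[S]+\nu^+.$$
By Proposition 4.4, applied at both cuts, $\nu[S]$ is carried by $\{V=c\}$. So $|c|<1$ and $\mu[S]$ is carried by $\pm r(c)$. There is no atom at $-r(c)$, and Lemma 5.1(a) excludes one at $r(c)$. Thus $S$ is a soliton state. Its eigenvalues are simple by Lemma 5.1(c).

Now extract the profiles successively. Choose $x_n^k$ where the ul-norm of the current remainder is nearly attained, and take a local limit, which exists by equicontinuity. The positions diverge from each other, and $\sum_kQ(S^k)\le Q$. So the norms of the remainders tend to zero.

Cut out the first $K$ profiles as above. The remaining pieces have small ul-norm when $K$ is large. By Lemma 2.4, applied to regular approximations, their limits contain no $s_l$ and no eigenvalue with argument above a number that tends to zero as $K\to\infty$. Proposition 4.3 then gives $\sum_k\nu[S^k]=\nu-\mu$. ∎

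*Proof of Theorem 1.2.* The measures $\nu[q^J_{\rm sol}]\le\nu$ are tight. By Lemma A.4, $q^J_{\rm sol}$ converges to a solution $q_{\rm sol}$, in the ul-norm uniformly in $t$. By Lemmas A.2 and A.4 we can also remove all eigenvalues $z_j$, $j>J$, from $q$. The resulting solution has the same $\mu$, $s_l$ and $b_j$ for $j\le J$, and it tends to $q$ in the ul-norm uniformly in $t$ as $J\to\infty$. So we may assume that there are finitely many eigenvalues.

Remove these as well, obtaining $q^0$ with Jost solutions $\psi^0_\pm$. By Lemmas A.2 and A.3, $q$ is recovered from $q^0$ by the product of Bäcklund matrices determined by the germs
$$\chi_j=\psi^0_--b_j\psi^0_+=(\phi^0_+,\phi^0_-)\binom{-b_je^{i\theta}}{e^{-i\theta}}.$$
The solution $q_{\rm sol}$ is obtained from zero with the germs $(-\tilde b_je^{i\theta},e^{-i\theta})$.

Let $t_n\to\infty$ and $x_n/t_n\to c\notin\{V(s_l)\}$. By the preceding proof, $x_n$ are vacuum points for $q^0(t_n)$. At $x_n+y$, for any $y\in[0,1]$, we therefore have $(\phi^0_+,\phi^0_-)\to\operatorname{diag}(a^+,a^-)$. Up to a scalar factor and a matrix tending to the identity, $\chi_j$ equals $(-b_j\frac{a^+}{a^-}e^{i\theta},e^{-i\theta})$. For each $j$ there are two cases.

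- Suppose $x_n-V(z_j)t_n=O(\log t_n)$. Propositions 4.3 and 4.4 and Lemma 5.1(b) give $b_ja^+/a^-=\tilde b_j$.
- Suppose $|x_n-V(z_j)t_n|/\log t_n\to\infty$. By (2.1), one of the functions $e^{\pm2i\theta}$ tends to zero at $z_j$ with all its derivatives. Up to scalar factors and modulo $(z-z_j)^{m_j}$, the two germs then differ by a triangular matrix tending to the identity.

By Lemma A.3, the parameters of corresponding Bäcklund matrices differ by $o(1)$. Formula (A.2) and dominated convergence give $\|q-q_{\rm sol}\|_{L^2(x_n,x_n+1)}\to0$.

Finally, let $q(0)\in H^1$. By [PSh], the flow conserves a functional of the form
$$\|q_x\|_2^2+\int O\big(|q_x||q|^3+|q|^4+|q|^6\big)\,dx.$$
Equicontinuity gives $\|q\|_\infty^2\le\varepsilon\|q_x\|_2+C_\varepsilon$ for every $\varepsilon>0$, uniformly in $t$. So $q(t)$ is bounded in $H^1$.

Next, apply (2.8) and its reflection to approximations of $q(0)$ that are bounded in $H^1$. Since $\eta_R^2\le C/R$, we get $\nu(|z|^{\pm1}>R)\le C/R$. Hence $\sum_jm_j\gamma_j(|z_j|^{1/2}+|z_j|^{-1/2})<\infty$. By (A.2), $q^J_{\rm sol}\to q_{\rm sol}$ uniformly, and by (A.3) each $q^J_{\rm sol}$ has bounded $x$-derivative. So $q-q_{\rm sol}$ is uniformly continuous in $x$, uniformly in $t$. The pointwise statement follows. ∎

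**Remark 6.1.** Take $p\in C_c^\infty$ with an eigenvalue, for instance an approximation of a soliton. Let $\beta_*$ be the infimum of those $\beta>0$ for which $\beta p$ has an eigenvalue. By Hurwitz's theorem, $\beta_*p$ has none. By (2.6), eigenvalues of nearby multiples stay in a compact subset of $X$, so they accumulate at a positive zero of $a[\beta_*p]$. For the data $\beta_*p$ we thus have $q_{\rm sol}=0$, while $\mu$ has unbounded density. Theorem 1.1(a) implies $\sqrt t\,\|q(t)\|_\infty\to\infty$.

## Appendix A. The Bäcklund transformation

Fix $\lambda_0=\delta e^{i\gamma/2}$ with $0<\gamma<\pi$, and $z_0=\lambda_0^2$. For $\psi\in\mathbb C^2\setminus\{0\}$ put
$$d=e^{i\gamma/2}|\psi_1|^2+e^{-i\gamma/2}|\psi_2|^2,\qquad\omega=e^{i\varphi}=\frac{\bar d}{|d|},\qquad\beta=-\frac{2i\sin\gamma\,\bar\psi_1\psi_2}{|d|},$$
$$D(\lambda)=\begin{pmatrix}\omega\lambda/\delta-\bar\omega\delta/\lambda&-\bar\beta\\ \beta&\bar\omega\lambda/\delta-\omega\delta/\lambda\end{pmatrix}. \tag{A.1}$$
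Then $|\varphi|\le\gamma/2$, $|\beta|\le\gamma$ and $D(\lambda_0)\psi=0$. Moreover $\det D=nn^*$, where $n$ and $n^*$ are the first diagonal entry for $\varphi=-\gamma/2$ and $\varphi=\gamma/2$. We have $n/n^*=B_{z_0}$. The adjugate of $D$ has the same form, with parameters $(\bar\omega,-\beta)$.

**Lemma A.1.** *Let $q$ be a $C^\infty$ solution and let $\psi$ solve the Lax pair at $\lambda_0$. Then*
$$\hat u=\omega^2u+\delta^{-1}\omega\beta,\qquad\hat v=\bar\omega^2v-\delta\bar\omega\beta \tag{A.2}$$
*solves (1.1), $D$ intertwines the two Lax pairs, and*
$$D_x=\hat LD-DL,\qquad|\hat q|^2-|q|^2=4\varphi_x. \tag{A.3}$$

*Proof.* Let $P=A+L$, $\partial_\pm=\partial_t\pm\partial_x$ and $\hat P=(\partial_+D+DP)D^{-1}$. There is no pole at $\lambda_0$, because $(\partial_+D+DP)\psi=\partial_+(D\psi)=0$. The symmetries $\sigma_3D(-\lambda)\sigma_3=-D(\lambda)$ and $\sigma_2\overline{D(\bar\lambda)}\sigma_2=D(\lambda)$ remove the other three poles. So $\hat P$ is a polynomial of the form $\frac i2\lambda^2\sigma_3-i\lambda[\hat v]+ih\sigma_3$ with $h$ real.

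Compare coefficients in $\hat PD=\partial_+D+DP$. The $(2,1)$ entry gives $\hat v$. The $(1,1)$ entry gives $h=-\frac12|\hat v|^2$ and $\partial_+\varphi=\frac12(|\hat v|^2-|v|^2)$. The same computation for $A-L$ gives $\hat u$ and $\partial_-\varphi=\frac12(|u|^2-|\hat u|^2)$. ∎

A *finite multi-soliton* is the result of finitely many such transformations applied to zero.

**Lemma A.2.** *Let $q$ be an $L^2$ solution with $a(z_0)=0$, and take $\psi=\psi_+(z_0)$. Then $\hat q$ is an $L^2$ solution satisfying (A.3). Its Jost solutions are $D\psi_\pm/n$, and $\nu[\hat q]=\nu-4\gamma\delta_{z_0}$.*

*Proof.* For a smooth solution, $\psi$ is parallel to $e_1$ to the right of the support and to $e_2$ to the left. There $D$ equals $\operatorname{diag}(n,n^*)$ and $\operatorname{diag}(n^*,n)$, respectively. This gives the claims, with $\hat a=a/B_{z_0}$.

In general, approximate $q$ and choose eigenvalues converging to $z_0$. At each time the transforms converge in $L^2_{\rm loc}$. By (A.3) their charges converge to $Q(\hat q)=Q-4\gamma$, so they converge in $L^2$. ∎

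**Lemma A.3.** *Let $\chi_j$ be $\mathbb C^2$-valued holomorphic germs at $z_j$, $j\le J$, with $\chi_j(z_j)\ne0$. There is a unique product $\mathbf D$ of matrices (A.1), with $m_j$ factors belonging to $z_j$ in a prescribed order, such that $\mathbf D\chi_j=O((z-z_j)^{m_j})$ for all $j$.*

*If two sequences of germs are related by holomorphic matrices $G_n\to1$ near the $z_j$, then the parameters $(\omega,\beta)$ of corresponding factors differ by $o(1)$.*

*Proof.* Suppose the first factor $D$ belongs to $z_1$. It must annihilate $\chi_1(z_1)$, since the determinant of the remaining factors vanishes only to order $m_1-1$. This determines $D$. The new germs are $D\chi_1/(z-z_1)$ and $D\chi_j$ for $j\ne1$. They do not vanish, because $\det D$ has only a simple zero at $z_1$. Continue inductively.

The parameters depend continuously on the kernel, which ranges over the compact space $\mathbb P^1$. So the first factors $D_n,D_n'$ of the two sequences differ by $o(1)$. The matrix $D_n'G_nD_n^{-1}$ relates the new germs. It is holomorphic near the $z_j$ and tends to $1$ on small circles around them, hence inside. Induction finishes the proof. ∎

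We define $q^J_{\rm sol}$ by applying this to zero with $\chi_j=(-\tilde b_je^{i\theta},e^{-i\theta})$. Then
$$\nu[q^J_{\rm sol}]=4\sum_{j\le J}m_j\gamma_j\delta_{z_j}.$$
Indeed, suppose that the current $a$ has a zero of order $l<m_j$ at $z_j$. The next kernel is spanned by $(\psi_--\tilde b_j\psi_+)/(z-z_j)^l$ at $z_j$, whose determinants with $\psi_\pm$ are non-zero. Its direction therefore tends to $e_1$ at $-\infty$ and to $e_2$ at $+\infty$. So the new Jost solutions are $D\psi_\pm/n^*$, the function $a$ is multiplied by $B_{z_j}$, and the charge increases by $4\gamma_j$.

**Lemma A.4.** *Let $q$ range over a bounded equicontinuous family. Let $\hat q$ arise from $q$ by finitely many transformations with $\sum\gamma\le\varepsilon$. Then $\|\hat q-q\|_{\rm ul}\to0$ uniformly as $\varepsilon\to0$.*

*Consequently, solutions generated by successive transformations with $\sum\gamma<\infty$ and tight measures $\nu$ converge to a solution. The convergence holds in $L^2$ at each time, and in the ul-norm uniformly in time.*

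*Proof.* After translation, consider $q_n\to S$ in $L^2_{\rm loc}$ and $\varepsilon_n\to0$. For $z=i$ and $z=2i$ we have $D/(\lambda/\delta-\delta/\lambda)=1+O(\gamma)$, uniformly in $\delta$. So the normalized products $G_n$ tend to $1$ uniformly in $x$.

From $\partial_xG_n=\hat L_nG_n-G_nL_n$ we get $\hat L_n-L_n\to0$ as distributions. Using both values of $z$, we find $\hat q_n\rightharpoonup S$. By (A.3), the charges of $\hat q_n$ and $q_n$ on any interval differ by at most $4\varepsilon_n$. So the convergence is strong in $L^2_{\rm loc}$.

The consequence follows from Proposition 2.5. The same bound on charges controls the spatial tails. ∎

**Lemma A.5.** *Every soliton state $S$ is an $L^2$-limit of finite multi-solitons. If $K=N+\sum_jm_j$ is finite, then $K$ transformations suffice.*

*Proof.* By Lemmas A.2 and A.4 we may assume $K<\infty$. Approximate $S$ by $q_n\in C_c^\infty$, and remove the $K$ eigenvalues of $q_n$ that converge to the $z_j$ and $s_l$. The remaining potential $q_n^0$ has charge tending to zero, and $q_n$ is a $K$-fold transform of it.

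Let $S_n$ be the $K$-fold transform of zero with the same parameters $(\omega,\beta)$ at $x=0$. By (A.2) and (A.3), these bounded parameters solve a polynomial system of differential equations in $x$, at most quadratic in the background. Gronwall's inequality gives $S_n-q_n\to0$ in $L^2_{\rm loc}$. By (A.3), $\limsup Q(S_n)\le Q(S)$. Hence $S_n\to S$ in $L^2$. ∎

If $\nu[S]=4\pi\delta_s$ with $s<0$, then $S$ is a limit of one-solitons with $\gamma\to\pi$. This is the algebraic soliton.
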